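\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\Z}{\mathbf Z}
\newcommand{\HH}{\mathcal H}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\TT}{\mathcal T}
\newcommand{\XX}{\mathcal X}
\newcommand{\YY}{\mathcal Y}
\newcommand{\BB}{\mathcal B}
\newcommand{\dist}{\operatorname{dist}}
\newcommand{\Mod}{\operatorname{Mod}}

\title{Scarcity of finite generation in mapping class groups of Heegaard splittings}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\section{Introduction}

In dimensions two and three, mapping class groups usually satisfy very strong finiteness conditions. For a compact surface \cite{Harer} or a Haken 3-manifold with incompressible boundary \cite{HongMcC}, each torsionfree finite-index subgroup of the mapping class group has a finite classifying complex. Kontsevich's finiteness conjecture for $B\mathrm{Diff}(M\ \mathrm{rel}\ \partial M)$ was proved for irreducible orientable manifolds in \cite{HatMcC}, and for all orientable ones in \cite{BBS}. The three-dimensional results are obtained by cutting along essential surfaces. We ask what survives for the other basic decomposition of a 3-manifold, the Heegaard splitting.

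Let $M=V\cup_\Sigma W$ be a Heegaard splitting of genus $g\ge2$ of a closed orientable 3-manifold. Its mapping class group, or Goeritz group, $\HH(M,\Sigma)$ consists of the orientation-preserving mapping classes of $\Sigma$ that extend over both handlebodies. Minsky asked when this group is finitely generated \cite{Gordon}. It is finite when the Hempel distance is at least $4$ \cite{Namazi,J1}. It is finitely generated for strongly irreducible splittings of hyperbolic manifolds \cite{Ig1}, for single stabilizations of splittings of large distance \cite{J2}, and for the genus $3$ splittings of $S^3$ and $T^3$ \cite{FS,J3}. The general question is recorded as open in \cite{El}. We show that finite generation is a severe restriction on the splitting. The answer is simplest for mod $2$ homology spheres.

\bigskip
\noindent{\bf Corollary \ref{cor:sphere}} {\em Let $M$ be a closed hyperbolic 3-manifold with $H_1(M;\Z/2)=0$, and let $\Sigma$ be an irreducible Heegaard splitting of $M$. Then $\HH(M,\Sigma)$ is finitely generated if and only if $\Sigma$ is strongly irreducible.}
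\bigskip

\noindent The ``if'' direction is Iguchi's theorem \cite{Ig1}. The converse is new, and it involves no assumption of genericity or large distance. It applies for instance to the weakly reducible minimal genus splittings that arise from sufficiently complicated gluings \cite{Lackenby}.

In other manifolds there is one more family to consider. Call $\Sigma$ {\it tubular} if $M$ contains a closed surface $K$, nonzero in $H_2(M;\Z/2)$, such that one of the handlebodies is obtained from a regular neighborhood of $K$ by drilling out an $I$-fiber and attaching a single 1-handle. This forces $\chi(K)=3-g$. The standard splitting of a surface bundle is an example.

\bigskip
\noindent{\bf Theorem \ref{thm:main}} {\em Let $M$ be a closed orientable irreducible 3-manifold, other than $S^3$ or a lens space, and let $\Sigma$ be a Heegaard splitting of genus at least $4$. If $\HH(M,\Sigma)$ is finitely generated, then $\Sigma$ is strongly irreducible, or is a single stabilization of a strongly irreducible splitting, or is irreducible and tubular.}
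\bigskip

\noindent For hyperbolic $M$ the restriction on the genus is unnecessary. None of the three alternatives can be omitted, by \cite{Ig1}, \cite{J2}, and proposition~\ref{prop:example} respectively. We do not determine exactly which splittings of the last two kinds have finitely generated groups.

The elements responsible are the eyeglass twists of Freedman and Scharlemann \cite{FS}, which drag a handle of one handlebody around a meridian of the other. We prove that they do not all lie in a finitely generated subgroup. We never compute the group, which may move meridians about in an unknown way. Instead we fix one or two meridians and collapse them to marked points on a smaller surface. A word in a finite set of generators then gives a path in the Teichm\"uller space of that surface. Because every element of the group preserves both sets of meridians, the marked points cannot cross certain geodesics in the universal cover. A suitable eyeglass twist forces them to cross.

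The restrictions on the marked points come from the work of Masur and Schleimer \cite{MS} and Li \cite{Li} on projections of meridians. Tracking a marked point through the lifts of a curve is the viewpoint of \cite{KLS,LMS}. An early instance of infinite generation caused by compressing discs is McCullough's theorem on twist groups \cite{McCtwist}.

Section~\ref{sec:meridians} collects the facts we need about meridians, and section~\ref{sec:paths} constructs the paths. Section~\ref{sec:large} treats splittings in which some meridian misses two independent meridians of the other side, and section~\ref{sec:small} treats the remaining weakly reducible ones. The main theorem is assembled in section~\ref{sec:main}. The last section gives the tubular examples.

\section{Meridians and subsurface projections}
\label{sec:meridians}

A {\it curve} is an essential simple closed curve, taken up to isotopy. Curves and arcs are placed in minimal position. We write $T_c$ for a Dehn twist and $N(\cdot)$ for a regular neighborhood. A {\it meridian} of a 3-manifold $X$ is a curve in $\partial X$ that bounds a disc in $X$, and $\DD(X)$ is the set of meridians. A multicurve is {\it disc-busting} if it crosses every meridian. We often use the fact that if a one-holed torus in $\partial X$ contains a meridian, then its boundary bounds a disc.

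A splitting is {\it reducible} if $V$ and $W$ have a common meridian. It is {\it weakly reducible} if they have disjoint meridians, and otherwise it is {\it strongly irreducible} \cite{CG}. The disjoint meridians can be chosen nonseparating, since a separating meridian has nonseparating ones on both sides.

For a multicurve $C$ in $\Sigma$, let $\Sigma_C$ be the closed surface obtained by cutting along $C$ and collapsing each boundary circle to a marked point, called a {\it foot}. Arcs in $\Sigma-C$ become arcs between feet. If $d$ is a nonseparating meridian of $V$, then $V_d$ is the handlebody obtained by cutting $V$ along the disc, so that $\partial V_d=\Sigma_d$.

Let $d$ and $e$ be disjoint, nonisotopic meridians of $V$ and $W$, and let $a$ be an arc joining them. Let $\zeta$ be the band sum of $d$ and $e$ along $a$. The {\it eyeglass twist} $T_\zeta T_d^{-1}T_e^{-1}$ becomes trivial on $\Sigma_d$ and on $\Sigma_e$ when the feet are forgotten, so it lies in $\HH(M,\Sigma)$. On $\Sigma_e$ it pushes a foot along $a$, around $d$, and back. As a homeomorphism of $M$ it is isotopic to the identity \cite{FS}.

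We write $\CC(S)$ for the curve graph of $S$, and $\CC(S,y)$ for that of $S$ punctured at $y$. Distance is denoted by $\dist$, and distance between projections to a subsurface $X$ by $\dist_X$. For the annulus about a curve $\kappa$ we write $\dist_\kappa$. The following facts are standard \cite{MM1,MM2,Kra}.
\begin{enumerate}
\item[(P1)] If $X$ is not an annulus, and an essential component of $\alpha\cap X$ meets one of $\beta\cap X$ at most $N$ times, then $\dist_X(\alpha,\beta)$ is bounded in terms of $N$. Disjoint curves that both cut a subsurface, annular or not, have uniformly close projections to it.
\item[(P2)] If every vertex of a geodesic in the curve graph cuts $X$, then its endpoints have uniformly bounded $\dist_X$.
\item[(P3)] If $\alpha$ crosses a component $\kappa$ of a multicurve $C$, then $\dist_\kappa(\alpha,T_C^n\alpha)$ differs from $|n|$ by a bounded amount. If $\kappa$ is nonperipheral in an essential subsurface $X$, then $\dist_\kappa(\alpha,\beta)$ is determined up to bounded error by $\alpha\cap X$ and $\beta\cap X$.
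\item[(P4)] If $\phi$ is pseudo-Anosov, then $\dist(\alpha,\phi^n\alpha)\to\infty$ as $|n|\to\infty$. Pushing a puncture around a filling loop is pseudo-Anosov.
\end{enumerate}

Part (i) of the next theorem is lemma~11.7 of \cite{MS}. Part (ii) is theorem~1 of \cite{Li}; see also section~12 of \cite{MS}.

\begin{theorem}\label{thm:holes}
Let $V$ be a handlebody, and let $X$ be a connected essential subsurface of $\partial V$ of genus at least $2$.
\begin{enumerate}
\item[\rm(i)] Suppose that every meridian cuts $X$ and that $X$ contains a meridian. Then every meridian is within a universally bounded $\dist_X$ of a meridian contained in $X$.
\item[\rm(ii)] Suppose that each component of $\partial X$ is disc-busting. Then either $\DD(V)$ has $\dist_X$-diameter at most $12$, or $V$ is an $I$-bundle whose vertical boundary is a single annulus and $X$ is a component of its horizontal boundary.
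\end{enumerate}
\end{theorem}

\begin{lemma}\label{lem:wave}
Let $e$ be a nonseparating meridian of $W$, and let $\epsilon\ne e$ be a curve in $\Sigma$.
\begin{enumerate}
\item[\rm(i)] No arc of $\epsilon-e$ becomes an inessential loop in $\Sigma_e$.
\item[\rm(ii)] If $\epsilon$ is a nonseparating meridian of $W$, then some component $\epsilon'$ of $\epsilon-e$ becomes a meridian $\bar\epsilon$ of $W_e$.
\end{enumerate}
\end{lemma}

\begin{proof}
An inessential loop based at one foot would bound a disc containing the other foot. Every arc ending at the second foot would then run to the first. The first foot would have more endpoints than the second, which is impossible. This proves (i).

If $\epsilon$ misses $e$, take $\epsilon'=\epsilon$. It is essential in $\Sigma_e$ because it is nonseparating and is not parallel to $e$. Otherwise take the boundary arc of an outermost subdisc, and apply (i).
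\end{proof}

We call $\epsilon'$ a {\it wave} of $\epsilon$. The next lemma is a variant of theorem~10.1 of \cite{MS}.

\begin{lemma}\label{lem:spiral}
Let $X$ be a compact orientable irreducible 3-manifold, and let $Y$ be an essential subsurface of $\partial X$ containing a meridian. Let $C$ be a multicurve in $Y$ that crosses every meridian in $Y$. Assume either that $C$ is connected, or that $X$ is a handlebody and $Y=\partial X$. Then there are a system of meridians $\Delta$ and a constant $N$ such that each meridian $\alpha\subset Y$ crosses a component $\kappa$ of $C$ with $\dist_\kappa(\alpha,\Delta)\le N$.
\end{lemma}

\begin{proof}
Let $\Delta$ be a single meridian in $Y$ in the first case, and a complete system in the second. Choose it to have the fewest intersections with $C$. No component of $C$ is a meridian, so $\Delta$ crosses every component.

Suppose that $\alpha$ has large twisting about every component that it crosses. Put $\alpha$ and $\Delta$ in minimal position as follows: in an annulus about each such component, $\Delta$ consists of radial arcs, and every strand of $\alpha$ spirals across several of them. Each arc of $\alpha-\Delta$ can then be pushed off $C$ by sliding its endpoints along $\Delta$.

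Do this for the boundary arc of an outermost subdisc of $\alpha$. Surgery along that subdisc turns a component $\Delta_0$ of $\Delta$ into two meridians, whose numbers of intersections with $C$ add up to that of $\Delta_0$. Both cross $C$, so each has fewer intersections than $\Delta_0$. One of them can replace $\Delta_0$ in $\Delta$, contrary to minimality.
\end{proof}

In particular, meridians have bounded projection to the annulus about a disc-busting curve.

\begin{lemma}\label{lem:dual}
Let $X$ be a handlebody of genus at least $2$, and let $m$ be a nonseparating curve in $\partial X$ that is not a meridian. Then there is a curve $\gamma$ meeting $m$ once such that $\partial N(m\cup\gamma)$ is disc-busting.
\end{lemma}

\begin{proof}
We first extend $m$, one curve at a time, to a pants decomposition $C$ containing no meridian. If the process stopped early, there would be a complementary region $Y$, not a pair of pants, all of whose nonperipheral curves are meridians. If $Y$ has positive genus, then $\pi_1Y$ is generated by nonseparating curves. If $Y$ is planar, then three standard generators satisfy $a_1a_2=a_2a_3=a_1a_3=1$ in the free group $\pi_1X$, so $a_1=1$. In either case a boundary curve of $Y$ is a meridian, which is false.

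So $C$ exists, and it is disc-busting. Choose $\gamma_0$ meeting $m$ once and crossing every component of $C$, and put $\gamma=T_C^n\gamma_0$. This still meets $m$ once. By (P1) and (P3), a meridian that misses $\gamma$ twists roughly $n$ times about every component of $C$ that it crosses. So for large $n$, lemma~\ref{lem:spiral} shows that $\gamma$ is disc-busting. A meridian missing $\partial N(m\cup\gamma)$ would then lie in $N(m\cup\gamma)$. But then $\partial N(m\cup\gamma)$ would be a meridian missing $\gamma$.
\end{proof}

Now let $e$ be a nonseparating meridian of $W$ that is not a meridian of $V$. Choose a maximal family of disjoint meridians of $V$ that miss $e$ and whose union does not separate $\Sigma$. Let $k(e)$ be their number, and let $V_+$ be the handlebody obtained by cutting $V$ along them. Put $F_+=\partial V_+-N(e)$. Let $B_0\subset V$ be the union of a collar $F_+\times I$ with the $k(e)$ 1-handles dual to the family. For meridians $d$ of $V$, the number $k(d)$ is defined symmetrically.

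\begin{lemma}\label{lem:k}
With this notation, the following hold.
\begin{enumerate}
\item[\rm(i)] The curve $e$ is disc-busting in $V_+$.
\item[\rm(ii)] Every meridian of $V$ missing $e$ bounds a disc in $B_0$, and $k(e)$ does not depend on the family.
\item[\rm(iii)] If $k(e)\le g-2$, then no meridian of $V$ lies in or bounds a one-holed torus containing $e$, and none meets $e$ exactly once.
\item[\rm(iv)] If $\Sigma$ is irreducible, then $k(e)\le g-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
If a meridian of $V_+$ missed $e$, then a nonseparating one would, and the family would not be maximal. This proves (i).

It follows that the frontier of $B_0$ in $V$ is incompressible, so discs can be isotoped off it. Hence the homology class of any meridian missing $e$ lies in the span of the family. This gives (ii).

In the situations of (iii), some meridian would bound a one-holed torus containing $e$. Outside that torus there would be $g-1$ independent meridians, contradicting (ii).

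Finally, $k(e)\neq g$ since $e$ is not a meridian of $V$. If $k(e)=g-1$, then $V_+$ is a solid torus. A curve in $\partial V_+-e$ enclosing the feet of all the 1-handles is then a meridian of both $V$ and $W$. This proves (iv).
\end{proof}

\section{Paths in Teichm\"uller space}
\label{sec:paths}

Let $C$ be a multicurve in $\Sigma$, and let $S$ be a component of $\Sigma_C$ of genus at least $2$, with set of feet $P$. We regard the Teichm\"uller space $\TT(S,P)$ as the space of hyperbolic metrics on the closed surface $S$, modulo isotopies fixing $P$. It is contractible, and $\Mod(S,P)$ acts on it properly.

For $\sigma\in\TT(S,P)$ and a curve $\kappa$ in $S$, let $\kappa_\sigma$ be the $\sigma$-geodesic representative of $\kappa$, regarded as a curve in $S-P$. If it passes through a foot, we push it slightly to one side. Disjoint curves have disjoint representatives.

Consider collections of pairs $(\sigma,a)$, where $a$ is an arc or curve in $(S,P)$. Call such a collection {\it bounded} if it lies in the $\Mod(S,P)$-orbit of $Q\times\mathcal F$, for some compact $Q$ and finite $\mathcal F$. When a bounded collection is understood, we say that $a$ is {\it short} at $\sigma$. Two objects that are short at the same point have bounded intersection number. After enlarging the collection, shortness is preserved by each of the following operations:
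\begin{itemize}
\item forgetting feet;
\item joining two arcs at a common foot;
\item passing to the boundary of a neighborhood of one or two arcs;
\item replacing $\kappa$ by $\kappa_\sigma$.
\end{itemize}
Indeed, each operation is equivariant and has only finitely many outcomes on $Q\times\mathcal F$. For the same reason, a shortest closed geodesic is short at any point that occurs in a bounded collection.

Fix a finitely generated subgroup $\Gamma$ of $\Mod(\Sigma)$ and a finite set of curves $\mu$ that fills $\Sigma$. For $h\in\Gamma$, let $A(h)$ be the set of isotopy classes of essential arcs and curves in $(S,P)$ obtained by cutting the curves of $h\mu$ along $C$. Given a bounded collection, call $\sigma$ {\it admissible} if for some $h\in\Gamma$ every member of $A(h)$ is short at $\sigma$.

\begin{proposition}\label{prop:path}
There are a bounded collection and a point $\sigma_0$ with the following property. If $\eta\in\Gamma$ preserves each component of $C$ and each of its sides, then $\sigma_0$ is joined to $\eta\sigma_0$ by a path of admissible points.
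\end{proposition}

\begin{proof}
The intersection numbers among the curves of $h\mu$ do not depend on $h$. So the sets $A(h)$ have bounded size and bounded intersection numbers, and they fall into finitely many orbits under $\Mod(S,P)$. Since they fill, their stabilizers are finite. Choose a representative $A_i$ of each orbit, and a point $\tau_i\in\TT(S,P)$ for each. Say that $\sigma$ is {\it adapted} to $A$ if $(\sigma,A)$ is a translate of some $(\tau_i,A_i)$.

As $s$ runs over a finite symmetric generating set of $\Gamma$, the pairs $(A(h),A(hs))$ also fall into finitely many orbits. So points adapted to $A(h)$ and to $A(hs)$ are within some fixed Teichm\"uller distance $r$. Let $Q$ be the union of the closed $r$-balls about the $\tau_i$, and let $\mathcal F$ be the union of the $A_i$.

Choose $\sigma_0$ adapted to $A(1)$. Then $\eta\sigma_0$ is adapted to $A(\eta)=\eta A(1)$. Write $\eta$ as a word in the generators, choose a point adapted to $A(h)$ for each intermediate prefix $h$, and join successive points by Teichm\"uller geodesics.
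\end{proof}

From now on, ``bounded'' refers to constants that depend on $\Gamma$, $\mu$, and $C$, but not on $\eta$.

Fix a foot $y$ and a lift $\tilde y$ in the universal cover of $S$. Let $\ell$ be a lift of a curve $c$. Each metric $\sigma$ gives a geodesic representative $\ell_\sigma$, and we put
$$\TT_\ell=\{\sigma\in\TT(S,y)\mid \tilde y\in\ell_\sigma\}.$$
This is a bundle over $\TT(S)$ with fiber a line, so it is connected. If $\kappa\ne c$ is disjoint from $c$, then $\kappa_\sigma$ never passes through $y$ for $\sigma\in\TT_\ell$. Its class in $S-y$ is therefore constant on $\TT_\ell$, and we denote it by $\kappa_\ell$. In the same way, $c_\ell$ is defined by pushing the geodesic to the left of $y$.

Let $P_\lambda$ denote the push of $y$ along $\lambda\in\pi_1(S,y)$. Replacing $\sigma$ by $P_\lambda\sigma$ amounts to moving the foot from $\tilde y$ to $\lambda\tilde y$. Hence $c_{\lambda\ell}=P_\lambda c_\ell$.

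\section{Large weak reductions}
\label{sec:large}

\begin{theorem}\label{thm:large}
Let $e$ be a nonseparating meridian of $W$, not a meridian of $V$, with $2\le k(e)\le g-2$. Suppose that some meridian of $V$ misses $e$, is nonseparating in $\Sigma_e$, and is not a meridian of $W$. Then no finitely generated subgroup of $\HH(M,\Sigma)$ contains all the eyeglass twists.
\end{theorem}

Throughout this section $S=\Sigma_e$, with feet $y$ and $y'$. Attaching 2-handles to $B_0$ along $\partial F_+\times I$ gives a compression body $B$ with outer boundary $S$ and $k(e)$ 1-handles. Its inner boundary has one or two components, each of positive genus. The cocore of one of the 2-handles is an arc $b$ from the inner boundary to $y$.

Let $\XX$ be the set of meridians of $V$ that miss $e$. Let $\YY$ be the set of curves in $S-y$ that bound discs in $B-b$. By lemma~\ref{lem:k}, the curves of $\XX$ are essential in $S$, and forgetting $y'$ carries $\XX$ into $\YY$.

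Let $\BB$ be the group of homeomorphisms of $B_0$ that are the identity on its frontier in $V$. It contains the handle slides of $B_0$ and the twists about curves of $\XX$. Its elements extend over $V$, fixing $e$, and also over $B$. So $\BB$ preserves $\XX$ and $\YY$, and it permutes by conjugation the eyeglass twists formed from $e$ and a curve of $\XX$. It need not preserve $W$.

Let $\Gamma$ be a finitely generated subgroup of $\HH(M,\Sigma)$. We apply section~\ref{sec:paths} with $C=e$, choosing $\mu$ to contain a meridian of $V$ and two nonisotopic nonseparating meridians of $W$. The same is then true of every $h\mu$.

\begin{lemma}\label{lem:near}
There is a constant $R$ such that for each admissible $\sigma$, there are a meridian $\omega$ of $W_e$ and a curve $\beta\in\YY$ with $\dist(\omega_\sigma,\beta)\le R$ in $\CC(S,y)$.
\end{lemma}

\begin{proof}
Let $A(h)$ be short at $\sigma$. One of the two meridians of $W$ in $h\mu$ differs from $e$, and its wave gives a short meridian $\omega$ of $W_e$. So it suffices to find a short curve at bounded distance from $\YY$.

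Let $\alpha\in h\mu$ be a meridian of $V$. If it misses $e$ we are done, so assume that it crosses $e$. Choose $\beta\in\XX$ with the fewest intersections with $\alpha$. We claim that some arc $a$ of $\alpha-e$ misses $\beta$. This is clear if $\alpha$ misses $\beta$. Otherwise, surger $\beta$ along an outermost subdisc of $\alpha$. The resulting meridians have fewer intersections with $\alpha$, and they meet $e$ just where the boundary arc of the subdisc does. By minimality this arc meets $e$, and by lemma~\ref{lem:k}(iii) it meets $e$ at least twice. The claim follows.

Suppose that $a$ is a loop. Then it is essential in $S$ by lemma~\ref{lem:wave}, so it gives a short curve disjoint from $\beta$.

Suppose instead that $a$ joins $y$ to $y'$. Let $Z$ be the complement in $\Sigma$ of the one-holed torus $N(e\cup a)$. Then $Z$ contains $\beta$, and every meridian of $V$ cuts $Z$ by lemma~\ref{lem:k}(iii). By theorem~\ref{thm:holes}(i), the projection of $\alpha$ to $Z$ is at bounded distance from a curve of $\XX$ lying in $Z$. This projection is formed from $a$ and another arc of $\alpha-e$, so it is short. Forgetting $y'$ maps $\CC(Z)$ simplicially to $\CC(S,y)$, and the lemma follows.
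\end{proof}

Next we construct an eyeglass twist that carries the foot to a place where a particular meridian of $B$ becomes disc-busting.

\begin{lemma}\label{lem:block}
There are a curve $\delta\in\XX$, a curve $c\neq\delta$ in $S$ disjoint from $\delta$, a lift $\ell$ of $c$, and an eyeglass twist formed from $e$ and a curve of $\XX$, such that:
\begin{enumerate}
\item[\rm(i)] $\delta$ is nonperipheral in $S-c$;
\item[\rm(ii)] the twist acts on $(S,y)$ as a push $P_\lambda$, and $\ell$ crosses the axis of $\lambda$;
\item[\rm(iii)] $\delta_\ell$ crosses every curve of $\YY$.
\end{enumerate}
\end{lemma}

\begin{proof}
The compression body $B$ has at least two 1-handles and at most two inner boundary components. So one of the handles has a meridian $m$ that is nonseparating in $S$. Choose $c$ meeting $m$ once and missing the feet, and put $\delta=\partial N(m\cup c)$. Then (i) holds. The curve $\delta$ bounds a disc $D_\delta$, which cuts $B$ into a solid torus $U$ and a compression body $B'$.

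Since $B'$ still has a 1-handle, there is a separating disc $D_2$, with boundary in $\XX$, that cuts $B'$ into two pieces $B_1$ and $B_2$ with nontrivial fundamental groups. We may assume that $B_1$ contains $b$ and $D_\delta$. With the basepoint on $b$,
$$\pi_1B=G*\langle c\rangle,\qquad G=G_1*G_2,\qquad G_i=\pi_1B_i .$$

Choose nontrivial elements $a_i\in G_1$ and $a_i'\in G_2$, $1\le i\le r$, which include generating sets of $G_1$ and $G_2$. Put
$$w=\prod_{i=1}^r c\,a_i'\,c^{-1}a_i\ \in\ \overline G=G_1*cG_2c^{-1}.$$
Sliding $D_2$ around $c$ conjugates $G_2$ by $c$. Sliding a foot of the handle $U$ around a loop in $\partial B'$ multiplies $c$ on the left by an arbitrary element of $G$. Composing two such slides, we obtain $\theta\in\BB$ with $\theta(G)=\overline G$ and $\theta(c)=v=wc$.

Take the eyeglass twist formed from $e$ and $m$, with the arc that follows the based loop $c$ from $y$ to $m$, and conjugate it by $\theta$. The result acts as a push $P_\lambda$ around the meridian $\theta(m)$.

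Consider the tree dual to the lifts of the disc bounded by $\theta(m)$. The loop $\lambda$ lifts to the universal cover of $B$ as a loop around the disc dual to the edge from $\overline G$ to $v\overline G$. The element $wcw^{-1}=vw^{-1}$ has this edge on its axis. So the lift of $c$ stabilized by $wcw^{-1}$ meets the boundary of that disc algebraically once. Lifting further to the universal cover of $S$, we obtain a lift $\ell$ of $c$ that crosses the axis of $\lambda$ and corresponds to the coset $w\langle c\rangle$. This proves (ii).

Suppose that (iii) fails. Drag the end of $b$ along a path from $y$ to $c$ whose lift ends on $\ell$. We obtain an arc $b^*$ representing $w\langle c\rangle$, and a disc $D$ that misses $b^*$ and has essential boundary missing $\delta$. Since $B$ is irreducible, we may isotope $D_\delta$ off $D$. Cutting $b^*$ along $D_\delta$ then shows that
$$w\in G\,g_1\cdots g_n\,\langle c\rangle,$$
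where each $g_i$ is carried by the component of $U-D$ or of $B'-D$ adjacent to $D_\delta$.

If $D\subset U$, then that component of $U-D$ is simply connected, so $w\in G\langle c\rangle$. This contradicts the normal form of $w$. If $D\subset B'$, then that component of $B'-D$ carries a proper subgroup $G'$ of $G$, so $w\in G\cdot(G'*\langle c\rangle)$. Since $w$ begins with $c$, all of its $G$-syllables then lie in $G'$. But they generate $G$.
\end{proof}

The conclusions of lemma~\ref{lem:block} are preserved when all the data are moved by an element of $\BB$. This lets us place them far from $W$.

\begin{lemma}\label{lem:far}
For every $N$ there is $\phi\in\BB$ with $\dist(\phi\delta,\DD(W_e))\geq N$ in $\CC(S)$.
\end{lemma}

\begin{proof}
We first show that $\BB$ contains an element that is pseudo-Anosov on $S$. By (P4), sliding $D_2$ around a filling loop is pseudo-Anosov on the side of $\partial D_2$ that contains $m$. So some $m'\in\XX$ crosses $m$ in $S$. The meridians $\partial N(m\cup\gamma)$, with $\gamma$ meeting $m$ once, have unbounded projection to $S-m$. Choose one of them, $m''$, whose projection is far from that of $m'$. Then $m'$ and $m''$ fill $S$, so $T_{m'}T_{m''}^{-1}$ is pseudo-Anosov by Thurston's construction \cite{FM}.

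By the last hypothesis of theorem~\ref{thm:large} and lemma~\ref{lem:dual}, there is $\delta_0\in\XX$ that is disc-busting in $W_e$. By lemma~\ref{lem:spiral}, $\DD(W_e)$ has bounded projection to the annulus about $\delta_0$. Choose $\phi_0\in\BB$ with $\dist(\delta_0,\phi_0\delta)\ge N+2$, and put $\phi=T_{\delta_0}^n\phi_0$. For large $n$, (P2) and (P3) show that every geodesic from $\DD(W_e)$ to $\phi\delta$ contains a vertex that misses $\delta_0$. Such a geodesic has length at least $N$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:large}]
Suppose that $\Gamma$ contains all the eyeglass twists, and let $R$ be given by lemma~\ref{lem:near}. By lemma~\ref{lem:far}, we may choose the data of lemma~\ref{lem:block} so that
$$\dist(\delta,\DD(W_e))\ge R+2 .$$
Fix a curve $\rho$ in $S-c$ that crosses $\delta$. Let $\psi\in\BB$ be the twist about $\delta$. It fixes $c$, and we let it act on the universal cover of $S$ by the lift that fixes $\tilde y$.

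For each $n$ there is an eyeglass twist $\eta_n$ that acts as the push along $\psi^n\lambda$, and the axis of $\psi^n\lambda$ crosses the lift $\psi^n\ell$ of $c$. So for a suitable integer $j$, any path from $\sigma_0$ to $\eta_n^j\sigma_0$ meets $\TT_{\psi^n\ell}$ once $y'$ is forgotten. By proposition~\ref{prop:path}, it does so at an admissible point.

Apply lemma~\ref{lem:near} at that point, and translate by $\psi^{-n}$. We obtain a point $\sigma\in\TT_\ell$, a meridian $\omega$ of $W_e$, and a curve $\beta\in\YY$, such that
$$\dist(\omega'_\sigma,\beta)\le R,\qquad\text{where }\omega'=T_\delta^{-n}\omega .$$
We claim that the following four quantities are bounded independently of $n$.
\begin{enumerate}
\item $\dist_{\delta_\ell}(\omega'_\sigma,\beta)$. Each vertex of a geodesic from $\omega'_\sigma$ to $\beta$ projects to within $R$ of $\omega'$ in $\CC(S)$, while $\dist(\omega',\delta)=\dist(\omega,\delta)\ge R+2$. So every vertex crosses $\delta_\ell$, and (P2) applies.
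\item $\dist_{\delta_\ell}(\beta,\rho_\ell)$. This follows from lemma~\ref{lem:block}(iii) and lemma~\ref{lem:spiral}, applied in $B-N(b)$.
\item $\dist_\delta(\omega',\rho)$. Since $y$ lies on the geodesic $c$, the complement of a collar of $c$ is an essential subsurface of both $S$ and $S-y$. Geodesics meet it in the same essential arcs in either surface. By (P3), this quantity differs by a bounded amount from $\dist_{\delta_\ell}(\omega'_\sigma,\rho_\ell)$, which is bounded by the first two items.
\item $\dist_\delta(\omega,\rho)$. This follows from lemma~\ref{lem:spiral}, since $\delta$ is disc-busting in $W_e$.
\end{enumerate}
The last two items bound $\dist_\delta(\omega,T_\delta^{-n}\omega)$ independently of $n$, contrary to (P3).
\end{proof}

\noindent{\bf Remark.} Theorem~\ref{thm:large} places no restriction on $M$. Its hypotheses hold for the splittings of $S^3$ of genus at least $4$: take the genus $2$ splitting given by an unknotting tunnel of a nontrivial knot, let $e$ be the meridian of the tunnel, and stabilize. The theorem is therefore incompatible with the finite generation announced for these splittings in the preprint \cite{Ig2}. Nothing in this paper depends on \cite{Ig2}.

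\section{Small weak reductions}
\label{sec:small}

Let $d$ and $e$ be disjoint, nonisotopic, nonseparating meridians of $V$ and $W$ with $k(d)=k(e)=1$. By lemma~\ref{lem:k}, $e$ is disc-busting in $V_d$ and $d$ is disc-busting in $W_e$. Call $(V_d,e)$ an {\it $I$-bundle pair} if $V_d$ is an $I$-bundle whose vertical boundary is an annulus with core $e$.

\begin{theorem}\label{thm:small}
Suppose that $g\ge4$ and that neither $(V_d,e)$ nor $(W_e,d)$ is an $I$-bundle pair. Then no finitely generated subgroup of $\HH(M,\Sigma)$ contains all the eyeglass twists.
\end{theorem}

We now cut along both $d$ and $e$. There is a difficulty in doing so. A wave of a meridian of $V$ closes up to a meridian of $V_d$, but this may form many bigons with $e$ once the feet of $d$ are forgotten. The next lemma shows that a disjoint meridian of $W$ prevents this.

\begin{lemma}\label{lem:tight}
Let $g\geq3$. Let $\alpha$ and $\epsilon$ be disjoint nonseparating meridians of $V$ and $W$, with $(\alpha,\epsilon)\ne(d,e)$. Then $V_d$ has a meridian $\bar\alpha$, in minimal position with $e$, each of whose arcs in $\Sigma_{d\cup e}$ is either an arc of $\alpha$ or the join of two arcs of $\alpha$ at a common foot. The symmetric statement holds for $\epsilon$.
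\end{lemma}

\begin{proof}
Since $d$ is disc-busting in $W_e$, no meridian of $W_e$ meets $d$ just once or lies in a one-holed torus containing $d$. If $\alpha=d$ and $\epsilon\ne e$, then the meridian $\bar\epsilon$ of lemma~\ref{lem:wave} would miss $d$. By symmetry, it follows that $\alpha\ne d$ and $\epsilon\ne e$. Let $\alpha'$ and $\epsilon'$ be waves of $\alpha$ and $\epsilon$, which close up to meridians $\bar\alpha$ of $V_d$ and $\bar\epsilon$ of $W_e$.

Call an arc of $\alpha'-e$ {\it interior} if both of its ends are on $e$. We claim that no interior arc is a loop bounding a disc $\Delta\subset\Sigma_{d\cup e}$ with no foot of $e$ in its interior.

Suppose that there is such a loop, based at a foot $y$. Since $\alpha$ and $e$ are in minimal position, $\Delta$ contains a foot of $d$. The wave $\epsilon'$ misses the loop and crosses $d$. So $d$ cuts it into arcs, each with an end at a foot of $d$. If $\Delta$ contains both feet of $d$, then all these arcs lie in $\Delta$, and $\bar\epsilon$ lies in a one-holed torus containing $d$. This is impossible.

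So $\Delta$ contains just one foot $x$ of $d$. Every arc of $\epsilon'$ at $x$ then runs to $y$ inside $\Delta$, and hence is one of the two end arcs of $\epsilon'$. Either $\bar\epsilon$ meets $d$ once, or it meets $d$ twice and the two end arcs form a bigon with $d$. In the second case $\bar\epsilon$ can be isotoped off $d$. Both are impossible, and the claim is proved.

Thus the only arc of $\bar\alpha-e$ that can form a bigon with $e$ in $\Sigma_d$ is the join of the two end arcs of $\alpha'$. Removing that bigon joins the two neighboring arcs, and only the new arc can form a further bigon. Continue until $\bar\alpha$ is in minimal position. At each stage, one arc is a join of two arcs of $\alpha'$ and all the others are interior arcs.
\end{proof}

The surface $\Sigma_{d\cup e}$ is either connected of genus $g-2$, or has two components whose genera add up to $g-1$. Since $g\ge4$, it has a component $S$ of genus at least $2$. This component contains a foot $x$ of $d$ and a foot $y$ of $e$, and when $\Sigma_{d\cup e}$ is connected it contains all four feet.

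Let $\Gamma$ be a finitely generated subgroup of $\HH(M,\Sigma)$, and apply section~\ref{sec:paths} with $C=d\cup e$. Choose $\mu$ to contain $d$ and $e$, a meridian of $V_d$ in minimal position with $e$ in $\Sigma_d$, and a meridian of $W_e$ in minimal position with $d$ in $\Sigma_e$.

\begin{lemma}\label{lem:bounded}
As $\sigma$ ranges over the admissible points and $\kappa$ over the shortest closed $\sigma$-geodesics in $S$, the curves $\kappa_\sigma$ stay in a bounded subset of $\CC(S,y)$ and in a bounded subset of $\CC(S,x)$.
\end{lemma}

\begin{proof}
By symmetry it suffices to treat $y$. Forget the feet of $d$, and let $Z$ be the component of $\Sigma_d-e$ corresponding to $S$. Let $A(h)$ be short at $\sigma$. Then $V_d$ has a meridian $\bar\alpha$, in minimal position with $e$, all of whose arcs in $Z$ are short. If $h$ moves the pair $(d,e)$, this follows from lemma~\ref{lem:tight} applied to $(hd,he)$. If $h$ fixes the pair, it follows from the choice of $\mu$.

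By (P1), $\dist_X(\kappa_\sigma,\bar\alpha)$ is bounded for every nonannular subsurface $X\subset Z$ cut by both curves. Since $(V_d,e)$ is not an $I$-bundle pair, theorem~\ref{thm:holes}(ii) shows that $\DD(V_d)$ has bounded projection to $Z$. If $y$ is the only foot of $e$ in $S$, then $\CC(Z)=\CC(S,y)$ and we are done.

Suppose that $S$ also contains the other foot $y'$ of $e$. For each arc $a$ from $y$ to $y'$, let $Z_a$ be the complement in $\Sigma_d$ of the one-holed torus $N(e\cup a)$. Its boundary is disc-busting in $V_d$, because $e$ is. It is not a horizontal boundary component of an $I$-bundle structure as in theorem~\ref{thm:holes}(ii). For $Z_a$ has connected boundary, so the bundle would be a product, and $Z_a$ would be homeomorphic to $N(e\cup a)$, although its genus is at least $2$. Hence $\DD(V_d)$ has uniformly bounded projection to every $Z_a$.

Let $\kappa_0$ be the curve obtained at the base point $\sigma_0$. We have shown that $\dist_X(\kappa_0,\kappa_\sigma)$ is uniformly bounded for $X=Z$ and for every $X=Z_a$. Join these two curves by a geodesic in $\CC(Z)$. A vertex of it that is inessential in $S$ has the form $\partial Z_a$, and no two such vertices are adjacent. Every other vertex of the geodesic cuts $Z_a$. So by (P2), the two neighbors of $\partial Z_a$ are at bounded distance in $\CC(Z_a)$.

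Replacing each such vertex by a path in $\CC(Z_a)$, we obtain a path of bounded length whose vertices are all essential in $S$. Forgetting $y'$ gives a path of bounded length in $\CC(S,y)$.
\end{proof}

\begin{proof}[Proof of theorem~\ref{thm:small}]
Suppose that $\Gamma$ contains all the eyeglass twists. Fix a curve $c$ in $S$. By lemma~\ref{lem:bounded}, the shortest geodesic $\kappa$ at an admissible point $\sigma$ is at bounded distance from $c$ in $\CC(S)$. Taking $\sigma$-geodesic representatives along a path from $\kappa$ to $c$, we see that $c_\sigma$ also stays in bounded subsets of $\CC(S,y)$ and of $\CC(S,x)$.

Choose a filling element $\lambda\in\pi_1S$ and a lift $\ell_0$ of $c$ that crosses its axis. The lines $\ell_n=\lambda^n\ell_0$ are disjoint, and they occur in order along the axis. Fix lifts $\tilde x$ and $\tilde y$ of the feet. By (P4), the curves $c_{\ell_n}=P_\lambda^n c_{\ell_0}$ leave every bounded subset of $\CC(S,y)$ as $|n|\to\infty$, and the same holds with $x$ in place of $y$. So we may choose $n$ with the following two properties:
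\begin{itemize}
\item at no admissible point does $\tilde x$ or $\tilde y$ lie on the geodesic $\ell_n$ or $\ell_{-n}$;
\item at $\sigma_0$, both $\tilde x$ and $\tilde y$ lie between $\ell_{-n}$ and $\ell_n$.
\end{itemize}
Put $\tilde z=\lambda^{2n}\tilde x$. Along any path of admissible points starting at $\sigma_0$, the point $\tilde y$ stays between $\ell_{-n}$ and $\ell_n$, while $\tilde z$ stays between $\ell_n$ and $\ell_{3n}$. In particular, $\ell_n$ separates them throughout.

For each $\sigma$, identify the universal cover of $S$ isometrically with the upper half-plane so that $\ell_n$ is the imaginary axis and a third fixed point at infinity goes to $1$. Then $\tilde z-\tilde y$ is a continuous, nowhere zero, complex-valued function on $\TT(S,P)$. Along admissible paths from $\sigma_0$ its real part never vanishes.

There is an embedded arc $a$ from $y$ to $x$, missing the other feet, whose lift starting at $\tilde y$ ends at $\tilde z$. One obtains it from any such embedded arc by pushing $x$ around a suitable loop. Let $\eta$ be the eyeglass twist formed from $d$, $e$, and $a$. On $(S,P)$ it is the twist about $\partial N(a)$. So $\sigma_0$ is joined to $\eta\sigma_0$ by the path that keeps the metric fixed and moves $x$ along $a$, once around $y$, and back. Along this path, the argument of $\tilde z-\tilde y$ changes by $\pm2\pi$.

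Along the path given by proposition~\ref{prop:path}, the argument changes by less than $\pi$ in absolute value. This is impossible, since $\TT(S,P)$ is simply connected.
\end{proof}

\section{Irreducible manifolds}
\label{sec:main}

We can now prove the main theorem, in a slightly stronger form than the one stated in the introduction.

\begin{theorem}\label{thm:main}
Let $M$ be a closed orientable irreducible 3-manifold, other than $S^3$ or a lens space, and let $\Sigma$ be a Heegaard splitting of genus $g\ge4$. Suppose that the eyeglass twists lie in a finitely generated subgroup of $\HH(M,\Sigma)$. Then one of the following holds.
\begin{enumerate}
\item[\rm(i)] $\Sigma$ is strongly irreducible.
\item[\rm(ii)] $\Sigma$ is a single stabilization of a strongly irreducible splitting.
\item[\rm(iii)] $\Sigma$ is irreducible and tubular.
\end{enumerate}
If $M$ is hyperbolic, the same is true for every genus.
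\end{theorem}

\begin{proof}
Write $\Sigma$ as the $s$-fold stabilization of an unstabilized splitting $\Sigma'$. Then $\Sigma'$ has genus at least $2$, and it is irreducible by Waldhausen's theorem \cite{Wald}.

Suppose first that $s\ge1$ and that (ii) fails. Then $s\ge2$, or $\Sigma'$ is weakly reducible. In either case $\Sigma'$ has a nonseparating meridian $e$, on the $W$ side, with $k(e)\ge2-s$. By lemma~\ref{lem:k}(iv), we also have $k(e)\le g-s-2$ in $\Sigma'$. Stabilizing away from $e$ and its maximal family adds $s$ meridians to the family and leaves $V_+$ unchanged. So $2\le k(e)\le g-2$ in $\Sigma$. Each of the new meridians of $V$ is nonseparating in $\Sigma_e$. It meets a meridian of $W$ exactly once, so it is not a meridian of $W$. This contradicts theorem~\ref{thm:large}.

Now suppose that $s=0$ and that (i) fails. Choose disjoint nonseparating meridians $d$ of $V$ and $e$ of $W$. Both $k(d)$ and $k(e)$ lie between $1$ and $g-2$. If $k(e)\ge2$, then some member of the maximal family is nonseparating in $\Sigma_e$, as in lemma~\ref{lem:block}. It is not a meridian of $W$, since $\Sigma$ is irreducible. Again this contradicts theorem~\ref{thm:large}. The same argument applies to $d$, so $k(d)=k(e)=1$.

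By theorem~\ref{thm:small}, we may therefore assume that $(V_d,e)$ is an $I$-bundle pair. Adding to $V_d$ the 2-handle along $e$ gives an $I$-bundle over a closed surface $K$. The complement of this bundle is $W_e$ with a 2-handle attached, so it is connected. Thus $K$ is one-sided or nonseparating, and hence is nonzero in $H_2(M;\Z/2)$. So $\Sigma$ is tubular.

Finally let $M$ be hyperbolic. The assumption $g\ge4$ was used only to apply theorem~\ref{thm:small}. When $k(d)=k(e)=1$ we have $g\ge3$. If $g=3$, then $\Sigma_{d\cup e}$ consists of tori. Since $e$ and $d$ are disc-busting in $V_d$ and $W_e$, Jaco's handle addition lemma \cite{Jaco} shows that these tori are incompressible to both sides. This cannot happen in a hyperbolic manifold.
\end{proof}

Eyeglass twists are isotopic to the identity in $M$. So outside the three cases, the kernel of the map from $\HH(M,\Sigma)$ to the mapping class group of $M$ is not finitely generated either. Nor is the fundamental group of Johnson and McCullough's space of Heegaard splittings, which maps onto that kernel \cite{JM}. Likewise, $B\mathrm{Diff}(M,\Sigma)$ has no model with finite 1-skeleton, although $B\mathrm{Diff}(M)$ has finite type \cite{BBS}.

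\begin{corollary}\label{cor:hyp}
Let $\Sigma$ be an irreducible Heegaard splitting of a closed orientable hyperbolic 3-manifold $M$, and assume that $\Sigma$ is not tubular. Then $\HH(M,\Sigma)$ is finitely generated if and only if $\Sigma$ is strongly irreducible.
\end{corollary}

\begin{proof}
Iguchi proved that every strongly irreducible splitting of a closed orientable hyperbolic 3-manifold has finitely generated mapping class group. This is the index one case of corollary~1.3 of \cite{Ig1}. The converse is theorem~\ref{thm:main}.
\end{proof}

A manifold with $H_1(M;\Z/2)=0$ is orientable and has $H_2(M;\Z/2)=0$, so it has no tubular splittings. We obtain:

\begin{corollary}\label{cor:sphere}
Let $M$ be a closed hyperbolic 3-manifold with $H_1(M;\Z/2)=0$, and let $\Sigma$ be an irreducible Heegaard splitting of $M$. Then $\HH(M,\Sigma)$ is finitely generated if and only if $\Sigma$ is strongly irreducible.
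\end{corollary}

\section{Tubular splittings}
\label{sec:tubular}

We end by showing that the tubular exception is needed, even for hyperbolic manifolds. Let $F$ be a closed orientable surface of genus at least $2$, and let $M$ be the mapping torus of $\phi\in\Mod(F)$. Two fibers $F_1$ and $F_2$ cut $M$ into two products. Joining the fibers by a vertical tube in each product gives the standard splitting $\Sigma$. The meridians $d$ and $e$ of the two tubes are disjoint, and both $(V_d,e)$ and $(W_e,d)$ are $I$-bundle pairs. So $\Sigma$ is weakly reducible and tubular.

\begin{proposition}\label{prop:example}
If $\phi$ moves every vertex of $\CC(F)$ sufficiently far, then $M$ is hyperbolic, $\Sigma$ is irreducible, and $\HH(M,\Sigma)$ is finitely generated.
\end{proposition}

\begin{proof}
Such a $\phi$ is pseudo-Anosov, so $M$ is hyperbolic. Suppose that $(\alpha,\epsilon)\ne(d,e)$ is another pair of disjoint nonseparating meridians, and let $\bar\alpha$ and $\bar\epsilon$ be given by lemma~\ref{lem:tight}. In each $F_i$ their arcs are essential loops with bounded intersection numbers, so their projections to $\CC(F_i)$ are uniformly close. By section~12 of \cite{MS}, the projections of a meridian to the two ends of a product $I$-bundle are also uniformly close. Applying this in $V_d$ and in $W_e$, we find that $\phi$ moves some curve a bounded distance, contrary to hypothesis.

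So the pair $(d,e)$ is unique. Hence $\Sigma$ is irreducible, since a common meridian would produce another pair, and $\HH(M,\Sigma)$ preserves $d$ and $e$.

Pass to the finite-index subgroup that preserves the sides of $d$ and $e$. It acts on $F_1\sqcup F_2$, with kernel contained in $\langle T_d,T_e\rangle$. Its image consists of the pairs of elements of $\Mod(F,\{x,y\})$, fixing each foot, that satisfy two conditions. They agree under the product structure of $V_d$ when $x$ is forgotten, and under that of $W_e$ when $y$ is forgotten.

Forgetting all the feet maps this image into the centralizer of $\phi$, which is virtually cyclic. The kernel is the fiber product of two copies of the pure $2$-strand braid group of $F$ over $\pi_1F\times\pi_1F$. A fiber product of finitely generated groups over a finitely presented quotient is finitely generated, and the proposition follows.
\end{proof}

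\end{document}
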